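\documentclass[11pt]{amsart}
\usepackage{mathpazo}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\trop}{trop}
\def\integ{{\mathbb Z}}
\def\rat{{\mathbb Q}}
\def\real{{\mathbb R}}
\def\cx{{\mathbb C}}
\def\ff{{\mathbb F}}
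\def\proj{{\mathbb P}}
\def\cala{{\mathcal A}}
\def\calc{{\mathcal C}}
\def\cald{{\mathcal D}}
\def\calp{{\mathcal P}}
\def\calt{{\mathcal T}}
\def\calx{{\mathcal X}}
\def\typeK{{\mathbf K}}
\def\typeR{{\mathbf R}}
\def\one{{\mathbf 1}}
\def\ra{\rightarrow}
\def\tensor{\otimes}
\def\iso{\cong}
\newcommand{\til}[1]{{\widetilde{#1}}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}

\begin{document}

\title[Cubic threefolds in arbitrary characteristic]{Stable
irrationality of cubic threefolds in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Engel, de Gaay Fortman and Schreieder have shown that a very general
complex cubic threefold is not stably rational.  We prove this in
every characteristic, including two.  We also show, in every
characteristic, that no odd multiple of the minimal curve class is
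algebraic on the generic principally polarized abelian variety of
dimension at least four.  The proofs rest on the rigidity of a
tropical Abel--Jacobi invariant.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth cubic threefold over an algebraically closed
field.  Much of what is known about the birational geometry of $X$ has
been read off from its intermediate Jacobian, a principally polarized
abelian fivefold.  This is how Clemens and Griffiths \cite{cg} proved
that $X$ is irrational over $\cx$, and how Murre \cite{murre} proved
it in odd characteristic.  Achter \cite{achter} constructed the
intermediate Jacobian in families over $\integ[1/2]$.  Ciurca
\cite{ciurca} has since extended the construction over $\integ$, and
proved irrationality in characteristic two.

Stable rationality is a harder problem, and has been settled only in
characteristic zero \cite{egfs}.  The purpose of this paper is to
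settle it, for the very general cubic threefold, in all
characteristics.  We say that \emph{$n$ times the diagonal of $X$
decomposes} if
\[
n[\Delta_X]=n[X\times x]+Z\quad\text{in }\CH_3(X\times X),
\]
where $x$ is a point and the support of $Z$ does not dominate the
first factor.

\begin{theoremintro}
\label{tha}
Let $X$ be a cubic threefold over an algebraically closed field of
arbitrary characteristic, whose coefficients are algebraically
independent over the prime field.  Then no odd multiple of the
diagonal of $X$ decomposes.  In particular, $X$ is neither stably
rational nor retract rational, and every dominant rational map
$\proj^3\dashrightarrow X$ has even degree.
\end{theoremintro}

Over an uncountable field, a very general cubic satisfies the
hypothesis.  Theorem \ref{thexplicit} gives explicit equations, with
ten parameters, for which the conclusion holds.

The obstruction lies in the classes of curves on the intermediate
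Jacobian.  The same argument applies to the generic abelian variety.

\begin{theoremintro}
\label{thb}
Let $(A,\theta)$ be the geometric generic principally polarized
abelian variety of dimension $g\ge4$ in characteristic $p\ge0$.  Let
$\ell\ne p$ be a prime and let $2\le c\le g-1$.  Then no odd multiple
of
\[
\theta^c/c!\in H^{2c}(A,\integ_\ell(c))
\]
is the class of an algebraic cycle with integer coefficients.  If
$p\neq2$ and $\ell=2$, this class is not in the $\integ_2$-span of
the algebraic classes; thus the integral Tate conjecture fails for
$A$.
\end{theoremintro}

\subsection{Stable rationality of hypersurfaces}

By work of Hotchkiss \cite{hotchkiss} and of B\"ohning, von Bothmer,
Pirutka and Zhang \cite{bbpz}, a very general hypersurface of degree
at least four and positive dimension is not stably rational, in any
characteristic other than two.  These results come from
specialization to a variety with a nonzero unramified cohomology
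class.  No such specialization is known for cubics, and some smooth
cubic threefolds are in fact stably rational \cite{tz}.

Over $\cx$, Theorems \ref{tha} and \ref{thb} are due to Engel, de Gaay
Fortman and Schreieder \cite{egfs}.  Their results do not imply the
same statements modulo any prime, because cycles specialize from
characteristic zero to characteristic $p$ and need not lift.  The
implication goes in the other direction: either of our theorems, for
a single prime $p$, contains the corresponding theorem over $\cx$.

\subsection{Minimal classes}

Voisin \cite{voisin} proved that the diagonal of a complex cubic
threefold decomposes if and only if the minimal class $\theta^4/4!$
of its intermediate Jacobian is algebraic.  Achter, Casalaina-Martin
and Vial \cite{acv} have developed obstructions of this kind in
positive characteristic.

To show that the minimal class is not algebraic, the authors of
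\cite{egfs} degenerate the abelian variety over a polydisc, so that
the vanishing cycles realize a regular matroid which is not cographic.
For cubic threefolds this is the matroid $R_{10}$, which Gwena
\cite{gwena} found at the Segre cubic.  A curve on the very general
fiber is defined only after a base change over which one has no
control.  They resolve the singularities of the new base and of the
family, and are led by monodromy to a linear problem on the
``Albanese graphs'' of $K_5$ and $K_{3,3}$.  That problem was solved
by computer in \cite{egfs}, and by hand in \cite{es}.

\subsection{The approach through valuations}

We borrow from \cite{egfs} the choice of degenerations, and the insight
that $K_5$ and $K_{3,3}$ are responsible for the obstruction.  We do
not use their results, and we handle the base change differently.

Each extension of a monomial valuation to the algebraic closure turns
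a curve on the geometric generic fiber into a tropical curve.  We
attach to it an Abel--Jacobi invariant, refined so as to remember the
parity of the class of the curve.  The invariant satisfies a tropical
form of Griffiths transversality.  For the two degenerations in
question, this prevents it from changing when the valuation crosses a
wall.  A single invariant therefore serves for a whole orthant of
valuations, just as if there had been no base change.  The faces of
dimension one and two of the orthant then impose conditions on it.
For a curve of odd class these are inconsistent, by a count of
crossings modeled on van Kampen's proof \cite{vk} that $K_5$ and
$K_{3,3}$ are not planar.

Our invariant is a variant of the tropical Ceresa and Abel--Jacobi
classes of \cite{zharkov,cel,acm}, and its refinement imitates the
harmonic volume of Harris \cite{harris}.  The use of transversality to
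make normal functions rigid on every cover of the base goes back to
Green, Voisin and Nori; see \cite{green,nori}.

\subsection{Outline}

Section \ref{secdeg} introduces the two types of degeneration.
Section \ref{sectrop}, which is pure linear algebra, studies the
tropical invariant.  In Section \ref{secab} we deduce that every curve
on an abelian variety of either type has even class (Theorem
\ref{theven}), and prove Theorem \ref{thb}.  In Section \ref{seccubic}
we deform the Segre cubic, compute its Prym variety, and prove Theorem
\ref{tha}.

\section{Degenerations}
\label{secdeg}

This section describes two configurations of vectors
(\ref{subsecconfig}) and the abelian varieties which degenerate
according to them (\ref{subsecav}).

\subsection{Configurations}
\label{subsecconfig}

A \emph{configuration} is a lattice $N$ with a finite spanning family
$(\delta_s)_{s\in S}$.  The signs of the $\delta_s$ will be
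immaterial.  We always write $\Lambda=\Hom(N,\integ)$.

For a connected graph $H$, let $N_H$ be the group of $0$-chains of
degree zero on $H$.  It is spanned by the boundaries of the edges, and
its dual is the group of integer-valued functions on the vertices
modulo constants.  The configuration $\typeK$ is $N_{K_5}$, with the
boundaries of the ten edges.

For the configuration $\typeR$, let $\Lambda$ be the group of
symmetric $5\times5$ integer matrices $\gamma$ with zero diagonal and
zero row sums.  Let $S$ be the set of pairs $\{i,j\}\subset
\{1,\dots,5\}$, and put $\delta_{ij}(\gamma)=\gamma_{ij}$.  This
realizes the matroid $R_{10}$.  The group $\mathfrak S_5$ permutes the
$\delta_{ij}$ transitively.  Consider the array
\begin{equation}
\label{eqmagic}
(d_{ij})=\begin{pmatrix}
\delta_{23}&\delta_{13}&\delta_{12}\\
-\delta_{14}&-\delta_{24}&-\delta_{34}\\
-\delta_{15}&-\delta_{25}&-\delta_{35}
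\end{pmatrix}.
\end{equation}
The conditions on rows $4$ and $5$ of $\gamma$ say that the last two
rows of \eqref{eqmagic} have sum $\delta_{45}$.  The other three
conditions say that each column has the same sum as the first row.
Thus \eqref{eqmagic} identifies $\Lambda$ with the group of $3\times3$
integer matrices whose row and column sums are all equal, and
$\delta_{45}$ is the common sum.  We draw two conclusions.

First, let $U=\rat^3/\rat(1,1,1)$, and let $e_1,e_2,e_3\in U$ be the
images of the standard basis.  Then
\begin{equation}
\label{eqcontract}
N_\rat/\rat\delta_{45}\iso U\tensor U,\qquad d_{ij}\mapsto e_i\tensor e_j.
\end{equation}
By symmetry, any three of the $\delta_s$ are linearly independent.
Similarly, the row relations show that any eight of them span $N$.

Second, $\Lambda$ is generated by the six $3\times 3$ permutation
matrices, subject only to the relation that the even ones and the odd
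ones have the same sum.  Evaluation on these matrices, twisted by the
sign character, identifies $N$ with $N_H$, where $H=K_{3,3}$ joins the
even permutations to the odd ones.  Here $d_{ij}$ becomes the boundary
of the edge between the two permutations which send $i$ to $j$.

From now on, $(N,(\delta_s))$ is either $\typeK$ or $\typeR$.  In both
cases we have $N=N_H$, with $H=K_5$ or $K_{3,3}$, and we regard the
edges of $H$ as elements of $S$.  Any two edges of $H$ lie on a common
circuit.  Hence an endomorphism of $N$ which has each $\delta_s$ as an
eigenvector is a scalar.

\subsection{Abelian varieties}
\label{subsecav}

If $f:B\ra A$ is a homomorphism between principally polarized abelian
varieties, $f^\dagger:A\ra B$ denotes its dual.  The Jacobian of a
smooth projective curve $C$ is $JC$.

Let $B$ be principally polarized, with split semistable reduction over
a discrete valuation ring with valuation $v$.  Grothendieck's monodromy
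pairing $\ang{\cdot,\cdot}_v$ is a positive definite form on the
character group of the toric part of the reduction.  We need two facts
from \cite[\S\S10, 12]{sga7}.  If $f:B\ra A$ is a homomorphism of such
varieties, then
\begin{equation}
\label{eqadjoint}
\ang{f^*\psi,\gamma}_v=\ang{\psi,f^{\dagger*}\gamma}_v.
\end{equation}
If $B=JC$, and $C$ has a semistable model with dual graph $G$ and local
equation $xy=h_e$ at the node $e$, then the character group is
$H_1(G,\integ)$ and
\begin{equation}
\label{eqpl}
\ang{\gamma,\gamma'}_v=\sum_e v(h_e)\gamma_e\gamma'_e.
\end{equation}
We also use that, over a normal Noetherian domain, a homomorphism
between the generic fibers of two semiabelian schemes extends uniquely
\cite[Prop.\ I.2.7]{fc}.

Fix an algebraically closed field $k$.  Let $R=k[[t_s:s\in S]]$, let
$K=\Frac R$, and let $\bar K$ be an algebraic closure.  A principally
polarized abelian variety $A/K$ has \emph{type} $(N,(\delta_s))$ if it
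satisfies the following two conditions.  It extends to a semiabelian
scheme $\cala/R$ whose closed fiber is a torus with character group
$\Lambda$; and
\begin{equation}
\label{eqtype}
\ang{\psi,\lambda}_v=\sum_{s\in S}v(t_s)\,\psi(\delta_s)\lambda(\delta_s)
\qquad(\psi,\lambda\in\Lambda)
\end{equation}
for every discrete valuation $v$, on a finite extension of $K$, whose
ring dominates $R$.

Such varieties exist over every $k$.  Mumford's construction
\cite[Cor.\ III.7.2]{fc}, applied to the period matrix
$\prod_st_s^{\psi(\delta_s)\lambda(\delta_s)}$, produces one, since
the monodromy pairing is the valuation of the period matrix
\cite{coleman}.

\begin{lemma}
\label{lemend}
If $A$ has type $\typeK$ or $\typeR$, then $\End(A_{\bar K})=\integ$.
\end{lemma}

\begin{proof}
An endomorphism $f$ is defined over a finite extension $K'$ of $K$.
The normalization $R'$ of $R$ in $K'$ is local, and $f$ and
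$f^\dagger$ extend to $\cala_{R'}$; so they act on $N$.  Give the $t_s$
arbitrary positive integer weights, and extend the resulting monomial
valuation to $K'$.  Then \eqref{eqadjoint} and \eqref{eqtype} show
that $f_*\delta_s\tensor\delta_s=\delta_s\tensor f^\dagger_*\delta_s$
for each $s$.  So $f_*$ is multiplication by an integer $n$.  Because
the reduction is toric, Poincar\'e reducibility shows that the rank
of $(f-n)_*$ is the dimension of the image of $f-n$.  Therefore $f=n$.
\end{proof}

\subsection{A remark on the prime two}

Our obstruction is $2$-torsion, so in characteristic two it cannot be
seen in $\ell$-adic Tate modules.  For this reason we work with
character groups of tori, which are lattices over $\integ$ in every
characteristic.  The extensions of $K$ which occur may be wildly
ramified or inseparable.  We never need a regular model of such an
extension, and the only singularities we resolve are those of curves
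and surfaces.

\section{Tropical curves}
\label{sectrop}

We define an invariant of a linear family of tropical curves (Section
\ref{subsecaj}) and show that it is unchanged across a wall (Section
\ref{subsecwalls}).  We then show that families which share an
invariant, and together cover the whole orthant, have even degree
(Section \ref{subsecparity}).

\subsection{The Abel--Jacobi invariant}
\label{subsecaj}

Let $\Gamma=\bigoplus_{s\in S}\rat t_s$ be the space of rational linear
forms on $\real^S$, and define
\[
Q:\Lambda\ra N\tensor\Gamma,\qquad
Q\lambda=\sum_st_s\lambda(\delta_s)\delta_s.
\]
If $x$ is a function on the vertices of an oriented graph, we write
$x_e^-$ and $x_e^+$ for its values at the tail and head of an edge $e$.

A \emph{linear curve} $T$ of \emph{degree} $m\in\integ$ consists of a
finite connected graph $G$, a cycle $u=(u_e)\in H_1(G,N)$, a class
$[\lambda]\in H^1(G,\Lambda)$, and a length $l_e\in\Gamma$ for each
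edge.  We require that there be a cochain $(\lambda_e)$ representing
$[\lambda]$, and a function $x$ from the vertices to $N\tensor\Gamma$,
such that
\begin{align}
x_e^+-x_e^-&=l_eu_e-Q\lambda_e&&\text{for each edge }e,\label{eqedge}\\
\textstyle\sum_e\lambda_e(a)u_e&=ma&&\text{for each }a\in N.\label{eqdeg}
\end{align}
Such a pair $(\lambda,x)$ is a \emph{framing}.  Loops and multiple
edges are allowed.  Reversing an edge changes the signs of $u_e$ and
$\lambda_e$, and affects nothing below.  Since $u$ is a cycle,
\begin{equation}
\label{eqbalance}
\sum_e(\varphi_e^+-\varphi_e^-)\tensor u_e=0
\end{equation}
for every function $\varphi$ from the vertices to an abelian group.

Consider pairs $(\nu,c)$, where $\nu:N\ra\ext2N\tensor\Gamma$ is linear
and $c:N\times N\ra N$ is bilinear.  We write $\nu=\sum_st_s\nu_s$.  A
pair is \emph{trivial} if
\begin{equation}
\label{eqtrivial}
\nu(a)=a\wedge P+\sum_st_s\,\delta_s\wedge(B-B^t)(a,\delta_s),
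\qquad c=B+B^t,
\end{equation}
for some $P\in N\tensor\Gamma$ and some bilinear $B:N\times N\ra N$;
here $B^t(a,b)=B(b,a)$.  To a framed linear curve we attach the pair
\begin{equation}
\label{eqaj}
\nu_T(a)=\sum_e\lambda_e(a)\,(x_e^-+x_e^+)\wedge u_e,\qquad
c_T(a,b)=\sum_e\lambda_e(a)\lambda_e(b)\,u_e.
\end{equation}
Let $\AJ(T)$ be its class modulo trivial pairs.

\begin{lemma}
\label{lemaj}
Let $T$ be a linear curve.
\begin{enumerate}
\item $\AJ(T)$ is independent of the framing.
\item For any framing, and all $r,s\in S$, the map $\nu=\nu_T$
satisfies
\[
\delta_s\wedge\nu_r(\delta_s)=\delta_r\wedge\nu_s(\delta_r).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Adding a constant $P$ to $x$ adds $2mP\wedge a$ to $\nu_T(a)$, which
is a trivial change.  For (a), it remains to consider a change of
$\lambda$ by the coboundary of a function supported at one vertex $v$.
Let $E_0$ be the set of loops at $v$, and let $E_1$ be the set of
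other edges at $v$, oriented away from $v$.  For some
$\kappa\in\Lambda$, we add $Q\kappa$ to $x(v)$ and add $\kappa$ to
$\lambda_e$ for each $e\in E_1$.

We have $\sum_{E_1}u_e=0$.  By \eqref{eqedge},
$(x_e^-+x_e^+)\wedge u_e=(2x(v)-Q\lambda_e)\wedge u_e$ for $e\in E_1$,
while $Q\lambda_e\wedge u_e=0$ for $e\in E_0$.  So $\nu_T(a)$ changes
by
\[
\Bigl(\sum_{e\in E_1}+\,2\sum_{e\in E_0}\Bigr)
\bigl(\lambda_e(a)Q\kappa-\kappa(a)Q\lambda_e\bigr)\wedge u_e,
\]
and $c_T$ changes by
$\sum_{E_1}(\lambda_e\tensor\kappa+\kappa\tensor\lambda_e)\tensor u_e$.
This is the trivial pair with $P=0$ and
\[
B=\sum_{e\in E_1}\lambda_e\tensor\kappa\tensor u_e+
\sum_{e\in E_0}(\lambda_e\tensor\kappa-\kappa\tensor\lambda_e)\tensor u_e.
\]

For (b), let $y$ and $z$ be the coefficients of $t_s$ and $t_r$ in $x$.
By \eqref{eqedge}, $\lambda_e(\delta_s)\delta_s\equiv-(y_e^+-y_e^-)$
modulo $\rat u_e$.  Applying \eqref{eqbalance} to
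$\varphi=y\wedge z$, we find
\begin{align*}
\delta_s\wedge\nu_r(\delta_s)
&=-\sum_e(y_e^+-y_e^-)\wedge(z_e^++z_e^-)\wedge u_e\\
&=-\sum_e(y_e^+\wedge z_e^-+z_e^+\wedge y_e^-)\wedge u_e.
\end{align*}
The last expression is symmetric in $y$ and $z$.
\end{proof}

Part (b) is the tropical form of Griffiths transversality.

\subsection{Walls}
\label{subsecwalls}

\begin{lemma}
\label{lemfour}
Let $W$ be a $\rat$-vector space of dimension four, and let
$\nu:W\ra\ext2W$ be linear.  Suppose that $a\wedge\nu(a)=q(a)\Omega$
for all $a$, where $q$ is a quadratic form and $\Omega\in\ext3W$.  Then
$\nu(a)=a\wedge P$ for some $P\in W$.
\end{lemma}

\begin{proof}
The polynomial $q(a)\,a\wedge\Omega$ vanishes identically, so $q=0$ or
$\Omega=0$.  Thus $a\wedge\nu(a)=0$.  Now use the exactness of the
Koszul complex.
\end{proof}

\begin{lemma}
\label{lemrigid}
Let $(L_s)\in\rat^S$ have at least two nonzero entries.  Let
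$\nu:N_\rat\ra\ext2N_\rat$ be linear, and suppose there is an
$\Omega\in\ext3N_\rat$ such that
$\delta_s\wedge\nu(\delta_s)=L_s\Omega$ for all $s$.  Then
$\nu(a)=a\wedge P$ for some $P\in N_\rat$.
\end{lemma}

\begin{proof}
For $\typeK$, a quadratic form on $N_\rat$ is determined by its values
on the $\delta_s$, and these may be prescribed freely.  So
$a\wedge\nu(a)=q(a)\Omega$, where $q(\delta_s)=L_s$, and Lemma
\ref{lemfour} applies.

Now consider $\typeR$.  We claim that if $L_r\ne0$, then there is a
$P_r\in N_\rat$ with
\begin{equation}
\label{eqclaim}
\nu(a)\equiv a\wedge P_r \pmod{\delta_r\wedge N_\rat}
\qquad\text{for all }a.
\end{equation}
By symmetry we may take $r=\{4,5\}$.  Use bars for images in
$W=N_\rat/\rat\delta_r=U\tensor U$, as in \eqref{eqcontract}, and in
its exterior powers.  Since $L_r\neq0$ we have $\bar\Omega=0$.
Therefore $\bar\nu(d_{ij})$ is divisible by $\bar d_{ij}=e_i\tensor
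e_j$.  Each row and column of \eqref{eqmagic} has sum $\delta_r$.  It
follows that $\bar\nu(\delta_r)$ has zero wedge product with each of
the six lines $\ext2(e_i\tensor U)$ and $\ext2(U\tensor e_j)$.  These
lines span
\[
\ext2W=(\operatorname{Sym}^2U\tensor\ext2U)\oplus
(\ext2U\tensor\operatorname{Sym}^2U).
\]
So $\bar\nu(\delta_r)=0$, and $\bar\nu$ descends to a map
$W\ra\ext2W$.  Each component of $a\wedge\bar\nu(a)$ is a quadratic
form on $U\tensor U$ which vanishes at the nine points $e_i\tensor
e_j$.  A form of bidegree $(2,2)$ on $\proj^1\times\proj^1$ which
vanishes on a $3\times3$ grid is zero.  So each component vanishes on
all pure tensors, and is a multiple of the determinant.  Lemma
\ref{lemfour} now gives \eqref{eqclaim}.

Choose $r\ne r'$ with $L_rL_{r'}\neq0$.  The image of $P_r-P_{r'}$ in
the three-dimensional space $N_\rat/\ang{\delta_r,\delta_{r'}}$ has
zero wedge product with every vector, and so is zero.  After changing
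$P_r$ by a multiple of $\delta_r$ and $P_{r'}$ by a multiple of
$\delta_{r'}$, we may assume that $P_r=P_{r'}=P$.  Then
\[
\nu(a)=a\wedge P+\phi(a)\,\delta_r\wedge\delta_{r'}
\]
for a linear form $\phi$.  Hence
$L_r\Omega=\delta_r\wedge\nu(\delta_r)=0$, so that
$\phi(\delta_s)\,\delta_s\wedge\delta_r\wedge\delta_{r'}=0$ for all
$s$.  Any three of the $\delta_s$ are independent and any eight span,
so $\phi=0$.
\end{proof}

Let $\Sigma=\real_{>0}^S$, with closure $\bar\Sigma$.  Let
$\Sigma^\circ\subset\Sigma$ be the set of points at which the vanishing
elements of $\Gamma$ form a space of dimension at most one.  It is the
complement of countably many subspaces of codimension two, and is
therefore connected and dense.

A linear curve $T$ is \emph{effective} at $\tau\in\bar\Sigma$ if
$l_e(\tau)\ge0$ for all $e$.  If moreover $\tau\in\Sigma$, let
$T(\tau)$ be the metric graph with lengths $l_e(\tau)$, the edges of
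length zero being contracted, together with the classes induced by $u$
and $[\lambda]$.  (The class $[\lambda]$ descends.  Indeed, $Q(\tau)$
is injective, so by \eqref{eqedge} $\lambda$ vanishes on each cycle
which is contracted.)

\begin{proposition}
\label{propwall}
Suppose that $T$ and $T'$ are effective at $\tau\in\Sigma^\circ$, and
that $T(\tau)\iso T'(\tau)$.  Then $\AJ(T)=\AJ(T')$.
\end{proposition}

\begin{proof}
Choose a cochain representing $[\lambda]$ on $T(\tau)$, and extend it
by zero to the contracted edges of $T$ and $T'$.  Complete these
cochains to framings, with $x$ and $x'$ vanishing at vertices which
lie over the same vertex of $T(\tau)$.  By \eqref{eqedge}, $x(\tau)$
and $x'(\tau)$ descend to the same function on the vertices of
$T(\tau)$.  Contracted edges do not contribute to \eqref{eqaj}.  So
$c_T=c_{T'}$, and $\nu_T-\nu_{T'}$ vanishes at $\tau$.

If $\nu_T\ne\nu_{T'}$, then $\nu_T-\nu_{T'}=L\nu$, where
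$L=\sum L_st_s$ spans the forms which vanish at $\tau$ and
$\nu:N_\rat\ra\ext2N_\rat$ is linear.  As the coordinates of $\tau$ are
positive, at least two $L_s$ are nonzero.  By Lemma \ref{lemaj}(b),
\[
L_r\,\delta_s\wedge\nu(\delta_s)=L_s\,\delta_r\wedge\nu(\delta_r)
\qquad\text{for all }r,s.
\]
Thus Lemma \ref{lemrigid} applies, and $(L\nu,0)$ is a trivial pair.
\end{proof}

\subsection{Parity}
\label{subsecparity}

Recall that $N=N_H$, where $H$ is $K_5$ or $K_{3,3}$.  Write
$a=\sum_ia_i[i]$ for $a\in N$, the sum being over the vertices of $H$.
Fix a vertex $o$, and put
\[
c_0(a,b)=\sum_ia_ib_i\,([i]-[o])\in N.
\]
This is symmetric, and $c_0(a,a)\equiv a\pmod{2N}$.

\begin{lemma}
\label{lemvk}
There is no family of homomorphisms $\mu_s:N\ra N_\rat$, indexed by
the edges $s$ of $H$, with the following two properties.
\begin{enumerate}
\item $\mu_s(\delta_s)\in\rat\delta_s$.
\item Put $\mu(s,r;\psi)=\psi(\mu_s(\delta_r))$.  If $s\ne r$, and
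$\psi\in\Lambda$ vanishes on $\delta_s$ and $\delta_r$, then
\[
\mu(s,r;\psi)=-\mu(r,s;\psi)\in\psi(c_0(\delta_s,\delta_r))+2\integ.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose there is such a family.  If $s$ and $r$ are disjoint edges,
then $c_0(\delta_s,\delta_r)=0$.  So
$\epsilon(s,r;\psi)=\frac12\mu(s,r;\psi)\bmod2$ is defined; it is
symmetric in $s$ and $r$, and additive in $\psi$.

Let $\one_i\in\Lambda$ be the indicator function of a vertex $i$, and
let $\one_s$ be that of the two ends of an edge $s$.  The edges
disjoint from $s$ form a circuit, so their boundaries have sum zero
for a suitable choice of signs.  Hence
$\sum_{r\cap s=\emptyset}\epsilon(s,r;\one_s)=0$.  Sum over $s$, and
use the relation $\one_s+\one_r=-\sum_{i\notin s\cup r}\one_i$ in
$\Lambda$.  The result is
\begin{equation}
\label{eqvk}
\sum_i\epsilon_i=0,\qquad\text{where }
\epsilon_i=\sum_{\{s,r\}}\epsilon(s,r;\one_i).
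\end{equation}
The last sum runs over the unordered pairs of disjoint edges of the
graph $H-i$, which is $K_4$ or $K_{2,3}$.

Fix $i$.  The integers $\mu(s,r;\one_i)$, for edges $s$ and $r$ of
$H-i$, form an alternating matrix, by (a) and (b).  Since $\mu_s$ is
linear, this matrix annihilates the cycles of $H-i$.  So it defines an
integral alternating form $E_i$ on $N_{H-i}$.  We have
\[
\epsilon_i=\tfrac12E_i(\omega_i)\bmod 2,\qquad
\omega_i=\sum_{\{s,r\}}\delta_s\wedge\delta_r,
\]
where each pair is ordered arbitrarily.  Given two vertices of $H-i$,
the number of pairs of disjoint edges which contain one vertex each is
$2$ or $6$.  So all the coordinates of $\omega_i$ are even.  Since
$N_{H-i}$ is a direct summand of the group of all $0$-chains,
$\omega_i\in2\ext2N_{H-i}$.  Consequently, $\epsilon_i$ depends only on
$E_i$ modulo $2$.

If $i\ne o$, then (b) shows that $E_i$ is even, and $\epsilon_i=0$.
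For $i=o$, it shows that $E_o(a,b)\equiv\sum_ja_jb_j\pmod2$.  Order the
vertices of $H-o$, putting the two trivalent vertices first in the case
of $K_{2,3}$.  On chains of degree zero, $E_o$ is congruent modulo $2$
to
\[
E(a,b)=\sum_{j<j'}(a_jb_{j'}-a_{j'}b_j).
\]
For disjoint edges, $E(\delta_s,\delta_r)$ is $\pm2$ if the ends of $s$
and $r$ alternate in the chosen order, and is zero otherwise.  There is
one alternating pair in $K_4$, and there are three in $K_{2,3}$.  So
$\epsilon_o=1$, which contradicts \eqref{eqvk}.
\end{proof}

\begin{proposition}
\label{propparity}
Let $\calt$ be a set of linear curves of degree $m$, all with the same
invariant $\AJ$.  Suppose that at each point of $\bar\Sigma$, some
member of $\calt$ is effective.  Then $m$ is even.
\end{proposition}

\begin{proof}
Suppose that $m$ is odd.  For $T\in\calt$, \eqref{eqdeg} gives
$c_T(a,a)\equiv a\pmod{2N}$.  So $c_0-c_T$ is symmetric with even
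diagonal, and has the form $B+B^t$.  We may therefore fix a
representative $(\nu,c_0)$ of the common invariant.  We will extract
from $\nu$ a family as in Lemma \ref{lemvk}.

Let $\tau\in\bar\Sigma$ be a rational point, and let $W\subset N_\rat$
be the span of those $\delta_s$ for which $\tau_s>0$.  Choose
$T\in\calt$ effective at $\tau$, and a framing for which $x$ vanishes
at some vertex.  There are $P$ and $B$ such that $c_0=c_T+B+B^t$ and
\begin{equation}
\label{eqcompare}
\nu(a)=\sum_e\lambda_e(a)(x_e^-+x_e^+)\wedge u_e+a\wedge P+
\sum_st_s\,\delta_s\wedge(B-B^t)(a,\delta_s).
\end{equation}
Suppose $\psi\in\Lambda$ vanishes on $W$.  Evaluate \eqref{eqedge} at
$\tau$, apply $\psi$, multiply by $\psi(u_e)$, and sum.  By
\eqref{eqbalance}, $\sum_el_e(\tau)\psi(u_e)^2=0$.  Since the lengths
are nonnegative and the graph is connected, we conclude that
\begin{equation}
\label{eqface}
l_e(\tau)=0\text{ whenever }u_e\notin W,\qquad
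x(\tau)\text{ takes values in }W.
\end{equation}

First let $\tau$ be the $s$-th standard basis vector, and write
$x(\tau)=\xi\delta_s$.  Then \eqref{eqcompare} gives
\begin{equation}
\label{eqray}
\nu_s(a)=a\wedge P_s+\delta_s\wedge\mu_s(a),
\end{equation}
where $P_s=P(\tau)$ and
\[
\mu_s(a)=\sum_e\lambda_e(a)(\xi_e^-+\xi_e^+)u_e+(B-B^t)(a,\delta_s).
\]
If $u_e\notin\rat\delta_s$, then
$\lambda_e(\delta_s)=-(\xi_e^+-\xi_e^-)$ by \eqref{eqedge} and
\eqref{eqface}.  So, modulo $\rat\delta_s$,
\[
\mu_s(\delta_s)\equiv-\sum_e\bigl((\xi_e^+)^2-(\xi_e^-)^2\bigr)u_e=0.
\]
This is property (a) of Lemma \ref{lemvk}.  Fix $\mu_s$ and $P_s$ in
this way for each $s$.

Next let $\tau$ be the sum of the $s$-th and $r$-th basis vectors, and
choose $T$, its framing, $P$ and $B$ anew.  Write
$x(\tau)=\xi\delta_s+\eta\delta_r$.  Let $\psi\in\Lambda$ vanish on
$\delta_s$ and $\delta_r$, and choose $\chi\in\Lambda_\rat$ with
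$\chi(\delta_s)=1$ and $\chi(\delta_r)=0$.  We apply $\chi\wedge\psi$
to $\nu_s(\delta_r)+\nu_r(\delta_r)$, noting that it kills every
multiple of $\delta_r$.  Computing once with \eqref{eqray} and once
with \eqref{eqcompare}, we obtain
\begin{equation}
\label{eqarea}
\mu(s,r;\psi)=\sum_e\lambda_e(\delta_r)(\xi_e^-+\xi_e^+)\psi(u_e)
+\psi\bigl((B-B^t)(\delta_r,\delta_s)\bigr).
\end{equation}
On the support of the integral cycle $\psi(u)$, \eqref{eqedge} and
\eqref{eqface} give
\[
\lambda_e(\delta_s)=-(\xi_e^+-\xi_e^-),\qquad
\lambda_e(\delta_r)=-(\eta_e^+-\eta_e^-).
\]
Adding \eqref{eqarea} to its counterpart with $s$ and $r$ exchanged,
we find
\[
\mu(s,r;\psi)+\mu(r,s;\psi)=
-2\sum_e(\xi_e^+\eta_e^+-\xi_e^-\eta_e^-)\psi(u_e)=0.
\]

Finally, consider a connected component of the support of $\psi(u)$.
On it, $\xi$ is constant modulo $\integ$.  The sum of
$\lambda_e(\delta_r)\psi(u_e)=-(\eta_e^+-\eta_e^-)\psi(u_e)$ over its
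edges is zero, so we may add a constant to $\xi$ on this component
without changing \eqref{eqarea}.  Thus we may take $\xi$ to be
integral, and then
$\xi_e^-+\xi_e^+\equiv\lambda_e(\delta_s)\pmod2$.  So $\mu(s,r;\psi)$
is an integer, congruent modulo $2$ to
\[
\psi\bigl((c_T+B+B^t)(\delta_s,\delta_r)\bigr)=
\psi(c_0(\delta_s,\delta_r)).
\]
This is property (b), and we have contradicted Lemma \ref{lemvk}.
\end{proof}

\section{Curves on abelian varieties}
\label{secab}

Let $A/K$ have type $\typeK$ or $\typeR$.  We show that the
tropicalizations of a curve in $A_{\bar K}$ are described by finitely
many linear curves (Section \ref{subsecval}).  The results of the
previous section then apply (Section \ref{subseceven}).

\subsection{Valuations}
\label{subsecval}

For $\tau\in\Sigma$, let $v_\tau$ be the monomial valuation of $K$
given on $R$ by
\[
v_\tau\Bigl(\sum a_It^I\Bigr)=\min\{I\cdot\tau:a_I\ne0\}.
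\]
For a fixed nonzero element of $R$, finitely many $I$ suffice to
compute this minimum for all $\tau$.  Let $Y$ be the set of valuations
$w:\bar K^\times\ra\real$ which extend some $v_\tau$, with the topology
of pointwise convergence.  Let $\rho:Y\ra\Sigma$ be the continuous map
$w\mapsto(w(t_s))_s$.

\begin{lemma}
\label{lemval}
With this notation:
\begin{enumerate}
\item For each $h\in\bar K^\times$ there is a finite set
$\Gamma_h\subset\Gamma$ such that, for each $w\in Y$, one has
$w(h)=l(\rho(w))$ for some $l\in\Gamma_h$.
\item The map $\rho$ is surjective, closed and open.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a nontrivial relation $\sum a_ih^i=0$ with $a_i\in R$.  Two of
its nonzero terms have the same valuation, so
$w(h)=(w(a_i)-w(a_j))/(j-i)$ for some $i\neq j$.  This proves (a).

By (a), the inverse image of a compact set is a closed subset of a
product of compact intervals.  So $\rho$ is proper, and hence closed.
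Each $v_\tau$ extends to $\bar K$, and $\aut(\bar K/K)$ permutes the
extensions transitively.  If $Y'\subset Y$ is open, the complement of
$\rho(Y')$ is therefore the image of the closed set
$Y\smallsetminus\aut(\bar K/K)\,Y'$.  So $\rho$ is open.
\end{proof}

Let $C/\bar K$ be a smooth projective connected curve, and let
$f:JC\ra A_{\bar K}$ be a homomorphism.  By Lemma \ref{lemend},
$ff^\dagger$ is an integer $m$.  Mark enough points on $C$ to make it
stable.

Let $V$ be a valuation ring of $\bar K$, of any rank, which dominates
$R$.  The pointed curve $C$ has a unique stable model over $V$; let
$G_V$ be its dual graph.  Since $R$ is excellent, $V$ is a filtered
union of normal finitely generated $R$-algebras.  So $f$ and
$f^\dagger$ extend to the semiabelian models over $V$, and induce maps
\[
f^*:\Lambda\ra H_1(G_V,\integ),\qquad
f^{\dagger*}:H_1(G_V,\integ)\ra\Lambda.
\]
We regard these as classes $u\in H_1(G_V,N)$ and
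$[\lambda]\in H^1(G_V,\Lambda)$.  The composition is $m$, which means
that \eqref{eqdeg} holds.  If $V$ is the ring of some $w\in Y$, give a
node with local equation $xy=h$ the length $w(h)$.  We write
$\trop_w(f)$ for this metric graph with its two classes.

\begin{lemma}
\label{lemfinite}
There are linear curves $T_1,\dots,T_n$ of degree $m$, and closed sets
$Y_1,\dots,Y_n$ which cover $Y$, with the following property.  If
$w\in Y_i$, then $T_i$ is effective at $\rho(w)$ and
$\trop_w(f)\iso T_i(\rho(w))$.
\end{lemma}

\begin{proof}
Let $V$ be as above.  Choose a normal finitely generated $R$-algebra
$O\subset V$ over which the stable model $\calc$, and the extensions of
$f$ and $f^\dagger$, are defined.  Let $b\in\spec O$ be the center of
$V$.  Since $V$ is strictly Henselian, any \'etale neighborhood of $b$
is dominated by a larger such algebra.  We may thus assume that there
are nonzero elements $h_e\in O$, indexed by the edges of $G_V$, such
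that the following holds at every geometric point $b'$ of $\spec O$
over the closed point of $\spec R$.
\begin{quote}
The dual graph $G'$ of $\calc_{b'}$ is obtained from $G_V$ by
contracting the edges with $h_e(b')\ne0$.  At a remaining node $e$,
$\calc$ has the \'etale local equation $xy=h_e$.  The contraction map
$H_1(G_V,\integ)\ra H_1(G',\integ)$ commutes with $f^*$ and
$f^{\dagger*}$.
\end{quote}
Indeed, over the strict Henselization at $b$ the first two assertions
are the local structure of a nodal curve.  The third holds there
because the character groups of the fibers of a semiabelian scheme
form a functorial \'etale sheaf \cite[Thm.\ I.2.10]{fc}, whose
generization maps for $\pic^0(\calc/O)$ are the contraction maps.
This sheaf is constructible, as is the variation of the dual graph, so
all three assertions spread to an \'etale neighborhood.

For $\psi\in\Lambda$ and $\gamma\in H_1(G_V,\integ)$, put
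\[
h_{\psi,\gamma}=\prod_eh_e^{\gamma_e\psi(u_e)}\cdot
\prod_st_s^{-\psi(\delta_s)\,\lambda(\gamma)(\delta_s)}\in\Frac O.
\]
By \eqref{eqadjoint}, \eqref{eqpl} and \eqref{eqtype}, this is a unit
in every discrete valuation ring of $\Frac O$ which dominates the
local ring $O_b$.  A normal Noetherian local domain is the intersection
of the discrete valuation rings of its fraction field which dominate
it.  So $h_{\psi,\gamma}$ is a unit at $b$.  It is bimultiplicative in
$\psi$ and $\gamma$; after inverting one element, we may assume that
all $h_{\psi,\gamma}$ are units of $O$.

The Riemann--Zariski space of valuation rings of $\bar K$ which
dominate $R$ is quasicompact, and the rings which contain a given $O$
form an open subset.  So there are finitely many algebras $O$ as above
such that each $w\in Y$ is nonnegative on one of them.  For each of
these, and each choice of $l_e\in\Gamma_{h_e}$, consider the closed set
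\[
Y(O,l)=\{w\in Y: w\ge0\text{ on }O,\text{ and }
w(h_e)=l_e(\rho(w))\text{ for all }e\}.
\]
These finitely many sets cover $Y$.  Call $w$ \emph{generic} if the
coordinates of $\rho(w)$ are linearly independent over $\rat$.  Since
$\rho$ is open, the generic points are dense.  So those $Y(O,l)$ which
contain a generic point already cover $Y$; take them to be the $Y_i$.

For $w\in Y(O,l)$, the equation $w(h_{\psi,\gamma})=0$ says that
\[
\sum_e\gamma_e\,\psi(l_eu_e-Q\lambda_e)\in\Gamma
\]
vanishes at $\rho(w)$.  If $w$ is generic, this form is zero.  As this
holds for all $\psi$ and $\gamma$, the cochain $(l_eu_e-Q\lambda_e)$ is
a coboundary.  Thus $(G_V,u,[\lambda],l)$ is a linear curve of degree
$m$.  The displayed description of the fibers of $\calc$ shows that it
has the required property.
\end{proof}

\subsection{Classes of curves}
\label{subseceven}

\begin{theorem}
\label{theven}
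Let $A/K$ have type $\typeK$ or $\typeR$.  For every smooth projective
connected curve $C/\bar K$ and every homomorphism
$f:JC\ra A_{\bar K}$, the integer $ff^\dagger$ is even.
\end{theorem}

\begin{proof}
Take $T_i$ and $Y_i$ as in Lemma \ref{lemfinite}, and let
$Y^\circ=\rho^{-1}(\Sigma^\circ)$.  By Proposition \ref{propwall},
there is a well-defined function on $Y^\circ$ whose value on
$Y^\circ\cap Y_i$ is $\AJ(T_i)$.  It has finitely many level sets.
Each is closed in $Y^\circ$, and hence also open.  By Lemma
\ref{lemval}(b), the image of a nonempty level set is open and closed
in the connected space $\Sigma^\circ$, and so is all of
$\Sigma^\circ$.

Fix one value of this function, and let $\calt$ be the set of those
$T_i$ with that invariant.  At each point of $\Sigma^\circ$, some
member of $\calt$ is effective.  Effectivity is a closed condition,
$\calt$ is finite, and $\Sigma^\circ$ is dense; so the same is true at
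each point of $\bar\Sigma$.  Now apply Proposition \ref{propparity}.
\end{proof}

Let $Z=\sum n_iZ_i$ be a $1$-cycle on a principally polarized abelian
variety $(B,\theta)$ of dimension $g$ over an algebraically closed
field.  The normalization $C_i$ of $Z_i$ gives a homomorphism
$f_i:JC_i\ra B$.  Following Matsusaka \cite{matsusaka}, put
$\alpha(Z)=\sum n_if_if_i^\dagger\in\End(B)$.  We recall the standard
properties of this endomorphism.  If $j:C\ra B$ is any morphism from a
smooth projective curve, inducing $f:JC\ra B$, then
$\alpha(j_*[C])=ff^\dagger$.  If $\phi$ is a homomorphism, then
$\alpha(\phi_*Z)=\phi\,\alpha(Z)\phi^\dagger$.  Finally, $\alpha(Z)=m$
if and only if $Z$ has $\ell$-adic class $m\theta^{g-1}/(g-1)!$.  So
Theorem \ref{theven} says that the class of each $1$-cycle on
$A_{\bar K}$ is an even multiple of the minimal class.

\begin{proof}[Proof of Theorem \ref{thb}]
Since $\theta\cdot\theta^2/2!=3\theta^3/3!$, we may assume that
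$c\ge3$.  Let $A_4/\bar K$ be an abelian fourfold of type $\typeK$ in
characteristic $p$, and let $E$ be an elliptic curve.  The moduli space
of principally polarized abelian varieties is irreducible in each
characteristic \cite[Cor.\ IV.5.10]{fc}.  So $A$ specializes to
$A_4\times E^{g-4}$, and cycles specialize compatibly with their
classes.  Restrict the specialized cycle to $A_4\times E^{c-3}$, where
it becomes a $1$-cycle, and push it forward to $A_4$.  These operations
take $\theta^c/c!$ to the minimal class $\theta^3/3!$ of $A_4$.  Both
assertions now follow from Theorem \ref{theven}.
\end{proof}

For cubic threefolds we need an unsymmetric form of Theorem
\ref{theven}.  It reflects the fact that the minimal class is algebraic
on a direct summand of a Jacobian, which is due to Beckmann and de Gaay
Fortman \cite{bgf}.  We give a direct argument, valid in every
characteristic.

\begin{corollary}
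\label{corsummand}
Let $A/K$ have type $\typeK$ or $\typeR$.  For any two homomorphisms
$f,g:JC\ra A_{\bar K}$, the integer $fg^\dagger$ is even.
\end{corollary}

\begin{proof}
Let $Z$ be a divisor on the symmetric square $C^{(2)}$, and let
$\til Z$ be its pullback to $C\times C$.  Write
$\til Z=\sum n_i(p_i,q_i)_*[C_i]$, with smooth curves $C_i$.  By
symmetry, $\sum n_i\deg p_i=\sum n_i\deg q_i$; call this number $d$.
The endomorphism $\tau_Z=\sum n_iq_{i*}p_i^*$ of $JC$ is self-dual for
the same reason.  Let $j:C^{(2)}\ra JC$ be an Abel map.  The pushforward
of $\til Z$ to $C^{(2)}$ is $2Z$, so
\[
2\alpha(j_*Z)=\sum n_i(p_{i*}+q_{i*})(p_i^*+q_i^*)=2d+2\tau_Z.
\]
Therefore $f\tau_Zf^\dagger=\alpha(f_*j_*Z)-d\,ff^\dagger$, which is
even by Theorem \ref{theven}.

Now let $Z$ represent the pullback of the polarization under $g\circ
j$.  Then $\tau_Z=\pm g^\dagger g$, and
$f\tau_Zf^\dagger=\pm(fg^\dagger)^2$.
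\end{proof}

\section{Cubic threefolds}
\label{seccubic}

We first review the Prym construction, in a form which allows
characteristic two (Section \ref{subsecprym}), and relate it to the
diagonal (Section \ref{subsecdiag}).  We then write down a cubic
threefold whose Prym variety has type $\typeR$ (Section
\ref{subsecsegre}).

\subsection{Prym varieties}
\label{subsecprym}

Let $X$ be a cubic threefold and let $M$ be a line in its smooth locus.
Projection from $M$ gives a morphism $X^*\ra\proj^2$, where $X^*$ is
the blowup of $X$ along $M$.  Call $M$ \emph{good} if every geometric
fiber is a reduced conic.

A reduced conic meets some line in two distinct points.  The
restriction of its equation to that line is nondegenerate, and splits
off as an orthogonal summand.  So if $M$ is good then, in any
characteristic, $X^*$ is given \'etale locally on $\proj^2$ by an
equation
\begin{equation}
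\label{eqconic}
xy+hz^2=0,
\end{equation}
with $h$ a function on the base.  The equations $h=0$ define the
discriminant $D\subset\proj^2$, the zero scheme of a quintic form.  The
lines $x=0$ and $y=0$ over $D$ define an \'etale double cover
$\til D\ra D$, with involution $\sigma$.  The singular points of $X^*$
are the vertices of the conics over the points where $h=dh=0$.  All of
this applies equally to a family of cubics with a good line.

Suppose that $X$ is smooth and $\til D$ is geometrically connected.
Then $D$ and $\til D$ are smooth, of genus $6$ and $11$.  The Prym
variety is $P=(1-\sigma)J\til D$.  Let $\iota:P\ra J\til D$ be the
inclusion, and define $\pi:J\til D\ra P$ by $\iota\pi=1-\sigma$.  The
next lemma is classical away from characteristic two, and is known
there as well \cite{ac,ciurca}; the proof is short.

\begin{lemma}
\label{lemprym}
The scheme-theoretic kernel of $\pi$ is the abelian variety
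$(1+\sigma)J\til D$.  There is a principal polarization of $P$ for
which $\iota^\dagger=\pi$.
\end{lemma}

\begin{proof}
A family of $\sigma$-invariant line bundles on $\til D$ acquires a
descent datum, locally on the base, after extraction of the square root
of a unit.  So $\ker\pi$ is the fppf image of $JD$, which is the
abelian variety $(1+\sigma)J\til D$.  It follows that the dual map
$\hat\pi:\hat P\ra J\til D$ is a closed immersion.  Since
$\hat\pi\hat\iota=1-\sigma$, its image is $P$.  Thus
$\iota=\hat\pi\phi$ for an isomorphism $\phi:P\ra\hat P$, and then
$\hat\iota=\phi\pi$.  Finally, $2\phi=\phi\pi\iota=\hat\iota\iota$ is a
polarization, and hence so is $\phi$.
\end{proof}

\subsection{The diagonal}
\label{subsecdiag}

Keep these hypotheses, and suppose that the base field is
algebraically closed.  The family of lines parametrized by $\til D$ is
a correspondence $\Phi\in\CH^2(\til D\times X)$, with transpose
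$\Phi^t$.  The following calculation goes back to Beauville
\cite{beauville}.

\begin{lemma}
\label{lemcylinder}
On divisor classes of degree zero on $\til D$, we have
$\Phi(1+\sigma)=0$ and $\Phi^t\Phi=\sigma-1$.
\end{lemma}

\begin{proof}
Since $M\iso\proj^1$, pullback and pushforward are inverse isomorphisms
between the groups of algebraically trivial classes in $\CH_1(X)$ and
$\CH_1(X^*)$.  So we may compute on $X^*$.  Let $W_c\subset X^*$ be the
line corresponding to $c\in\til D$.  Then $W_c+W_{\sigma c}$ is a fiber
of $X^*\ra\proj^2$, and its class is independent of $c$.  This gives
the first identity.

The only lines of the family which meet $W_c$ are $W_c$ and
$W_{\sigma c}$, so $\Phi^t[W_c]=n[c]+n'[\sigma c]$.  In the coordinates
\eqref{eqconic}, if $W_c$ lies on the branch $x=h=0$, then it meets the
branch $y=h=0$ transversally in one point.  So $n'=1$.  The sum $n+n'$
is the intersection number of $W_c$ with the inverse image of $D$,
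which is zero.
\end{proof}

The next argument is adapted from Voisin \cite{voisin}.

\begin{proposition}
\label{propdiag}
If $n$ times the diagonal of $X$ decomposes, then there are smooth
projective connected curves $C_i$, integers $n_i$ and homomorphisms
$f_i,g_i:JC_i\ra P$ such that
\[
\sum n_if_ig_i^\dagger=-n^2\quad\text{in }\End(P).
\]
\end{proposition}

\begin{proof}
Write $n[\Delta_X]=n[X\times x]+Z$.  The image in the first factor of
any component of $Z$ lies in an integral surface which is regular at
the generic point of that image.  Resolve these surfaces without
changing their regular loci.  We obtain a morphism $j:X'\ra X$ from a
smooth projective surface, possibly disconnected, and a cycle $Z'$ on
$X'\times X$ with $(j\times1)_*Z'=Z$.

Both $X\times x$ and its transpose act as zero on $\CH_1(X)$.  So
$Z'\circ j^*$ and $j_*\circ Z'^t$ both act as $n$, and
\[
n^2=Z'\circ(j^*j_*)\circ Z'^t\quad\text{on }\CH_1(X).
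\]
The correspondence $j^*j_*=(j\times j)^*[\Delta_X]$ is a $1$-cycle on
$X'\times X'$.  Write it as $\sum n_i(p_i,q_i)_*[C_i]$, so that it acts
as $\sum n_iq_{i*}p_i^*$.  Then
\begin{equation}
\label{eqcurves}
n^2=\sum n_i\,\Psi_i\circ\Psi_i'^t\quad\text{on }\CH_1(X),
\end{equation}
where $\Psi_i=Z'\circ q_{i*}$ and $\Psi'_i=Z'\circ p_{i*}$ lie in
$\CH^2(C_i\times X)$.

For any $\Psi\in\CH^2(C\times X)$, the composition $\Psi^t\Phi$ is a
divisor class on $\til D\times C$, and induces a homomorphism
$J\til D\ra JC$.  By Lemmas \ref{lemprym} and \ref{lemcylinder}, this
homomorphism kills $\ker\pi$.  So it equals $f^\dagger\pi$ for some
$f:JC\ra P$, and dually $\Phi^t\Psi$ induces $\iota f$.  Let $f_i$ and
$g_i$ be obtained in this way from $\Psi_i$ and $\Psi_i'$.  Composing
\eqref{eqcurves} with $\Phi$ and $\Phi^t$ gives
\[
-n^2\iota\pi=\iota\Bigl(\sum n_if_ig_i^\dagger\Bigr)\pi
\]
on the points of $J\til D$, and hence as homomorphisms.  Since $\iota$
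is injective and $\pi$ is surjective, the result follows.
\end{proof}

\subsection{Deformation of the Segre cubic}
\label{subsecsegre}

Over $\cx$, the appearance of $R_{10}$ at the Segre cubic is due to
Gwena \cite{gwena}.  We need equations which are valid over any
algebraically closed field $k$.  Choose $q_1,q_2,q_3\in k$, none equal
to $1$, with $q_1q_2q_3=1$.  Let $\proj^4$ be the hyperplane
\[
\sum_{i=1}^3\bigl((1-q_i)y_i+z_i\bigr)=0
\]
in the space $\proj^5$ with coordinates $y_1,y_2,y_3,z_1,z_2,z_3$.  Put
\begin{gather*}
F_0=(y_1+z_1)(y_2+z_2)(y_3+z_3)-y_1y_2y_3,\qquad
L_i=z_i\quad(1\le i\le3),\\
L_4=z_1+q_2z_2+q_2q_3z_3,\qquad L_5=q_1z_1+z_2+q_1q_3z_3.
\end{gather*}
Let $X_0\subset\proj^4$ be the cubic $F_0=0$, and let $M\subset X_0$ be
the line $z_1=z_2=z_3=0$.

\begin{lemma}
\label{lemsegre}
The line $M$ is good.  The discriminant $D_0$ is the union of the five
lines $L_i=0$, no three of which are concurrent.  The components of
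$\til D_0$ over $L_i=0$ can be labeled $D_i'$ and $D_i''$ in such a way
that, for $i\neq j$, $D_i'$ meets $D_j''$ and does not meet $D'_j$.
\end{lemma}

\begin{proof}
In the coordinates $x_i=y_i+z_i$ and $x_i'=q_iy_i$, the equations of
$X_0$ are
\[
x_1+x_2+x_3=x_1'+x_2'+x_3',\qquad x_1x_2x_3=x_1'x_2'x_3'.
\]
A point of $X_0$ is singular exactly when the six products $x_ix_j$ and
$x_i'x_j'$, for $i<j$, are equal.  If they vanish, we get the nine
points where $x_i=x_j'=1$ for one pair $(i,j)$ and the other
coordinates are zero.  Otherwise, we get the point where all
coordinates are equal.  None of these ten points lies on $M$, which is
given by $x_i'=q_ix_i$.

To find the conic over $\xi\in\proj^2$, put $z_i=w\xi_i$.  It is the
intersection, in $\proj^3$, of the plane
$\sum(1-q_i)y_i+w\sum\xi_i=0$ with the quadric
\[
\sum_{\rm cyclic}\xi_1y_2y_3+w\sum_{\rm cyclic}\xi_1\xi_2y_3
+w^2\xi_1\xi_2\xi_3=0.
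\]
If $\xi_1\xi_2\xi_3\ne0$, the substitution $y_i=\xi_i\eta_i$ turns the
quadric into
\[
(\eta_1+\eta_3+w)(\eta_2+\eta_3+w)=\eta_3(\eta_3+w).
\]
This is smooth, so its plane sections are reduced conics.  If, say,
$\xi_1=0$, the quadric is $y_1(\xi_3y_2+\xi_2y_3+\xi_2\xi_3w)=0$.  The
two factors cut out distinct lines on the plane, unless
$(\xi_3,\xi_2,\xi_2\xi_3)$ is proportional to
$(1-q_2,1-q_3,\xi_2+\xi_3)$.  That would force $q_2q_3=1$, and hence
$q_1=1$.  So $M$ is good.

Next, $X_0$ contains the five planes
\begin{gather*}
\Pi_i=\{x_i=x_i'=0\}\quad(1\le i\le3),\\
\Pi_4=\{x_j=x'_{j+1}\text{ for all }j\},\qquad
\Pi_5=\{x_j=x'_{j-1}\text{ for all }j\},
\end{gather*}
where the index $j$ is read modulo $3$.  The form $L_i$ vanishes on
$\Pi_i$, and $\Pi_i$ meets $M$ in a single point.  The lines of $\Pi_i$
through this point are components of the conics over $L_i=0$.  So
$D_0$ contains the five distinct lines $L_i=0$, and $\Pi_i$ gives a
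section $D_i'$ of the double cover over the $i$-th line.  Let $D_i''$
be the other section.

Because $X_0^*$ has exactly ten singular points, $D_0$ is a quintic
curve with exactly ten singular points.  It is therefore the union of
the five lines, and no three of these are concurrent.  Finally, any two
of the planes $\Pi_i$ meet in a single point, and so have no line in
common.  Thus $D_i'$ and $D_j'$ are disjoint, and $D_i'$ meets $D_j''$.
\end{proof}

Let $R=k[[a_{ij}:1\le i<j\le5]]$, with fraction field $K$.  Let
$\calx\subset\proj^4_R$ be the cubic
\begin{equation}
\label{eqcubic}
F_0+\sum_{i<j}a_{ij}G_{ij}=0,\qquad\text{where }
G_{ij}=\prod_{r\ne i,j}L_r.
\end{equation}
It contains $M$.  Since goodness is an open condition, $M$ is good in
every fiber.  We obtain a family $\cald/R$ of nodal quintics and an
\'etale double cover $\til\cald\ra\cald$.

\begin{proposition}
\label{proptype}
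The cubic $\calx_K$ is smooth, and its Prym variety has type $\typeR$
with respect to a suitable system of parameters $(t_{ij})$ of $R$.
\end{proposition}

\begin{proof}
Let $\xi$ be the node $L_i=L_j=0$ of $D_0$, and let $xy=t_{ij}$ be the
equation of $\cald$ there.  The vertex of the conic over $\xi$ is a
singular point of $X_0^*$, so it does not lie on the exceptional
divisor $w=0$.  Near $\xi$ we may therefore use the line $w=0$ to
obtain \eqref{eqconic}.  The deformation \eqref{eqcubic} changes only
the coefficient of $w^2$ in the equation of the conic.  So $\cald$ has
the local equation $h_0+\sum a_{rs}G_{rs}=0$, where $h_0$ defines
$D_0$.  The only $G_{rs}$ which does not vanish at $\xi$ is $G_{ij}$.
Hence, modulo the square of the maximal ideal of $R$, $t_{ij}$ is a
nonzero multiple of $a_{ij}$.  It follows that $R=k[[t_{ij}]]$.  In
particular each $t_{ij}$ is nonzero, so $\cald_K$ and $\calx_K$ are
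smooth.

By Lemma \ref{lemsegre}, the dual graph $\til G$ of $\til D_0$ has one
edge from $D_i'$ to $D_j''$ for each ordered pair $i\ne j$.  It is
connected, so $\til\cald_K$ is geometrically connected.  The group
$H_1(\til G,\integ)$ consists of the $5\times5$ integer matrices
$\gamma$ with zero diagonal and zero row and column sums, and
$\sigma\gamma=-\gamma^t$.  So $\ker(1+\sigma)$ is the lattice $\Lambda$
of $\typeR$.  In the exact sequence
\[
0\ra H_1(\til G,\integ)\ra C_1(\til G,\integ)\ra C_0(\til G,\integ)
\ra\integ\ra0,
\]
the two middle terms are free over the group ring of $\ang\sigma$.  So
$H_1(\til G,\integ)$, like $\integ$, has no Tate cohomology in odd
degree.  Therefore
\[
(1-\sigma)H_1(\til G,\integ)=\Lambda.
\]

The norm map $\pic^0(\til\cald/R)\ra\pic^0(\cald/R)$ is smooth.  Indeed,
on the Lie algebras of the fibers it is the trace map on
$H^1(\mathcal O)$, and the trace of an \'etale cover is a surjective
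map of sheaves.  So the identity component $\calp$ of its kernel is a
semiabelian scheme of relative dimension five.  Each of the generic
and closed fibers of $\calp$ contains the image of $1-\sigma$, and
equals it by dimension.  Thus the generic fiber is the Prym variety,
the closed fiber is a torus, and $\pi^*$ identifies the character
group of this torus with $(1-\sigma)H_1(\til G,\integ)=\Lambda$.

Under this identification, $\iota^*\gamma=\gamma+\gamma^t$.  Let
$\psi,\lambda\in\Lambda$, and write $\psi=\gamma+\gamma^t$.  The two
nodes of $\til\cald$ over $L_i=L_j=0$ both have equation $xy=t_{ij}$.
So \eqref{eqadjoint}, \eqref{eqpl} and Lemma \ref{lemprym} give
\[
\ang{\psi,\lambda}_v=\ang{\gamma,\pi^*\lambda}_v
=\sum_{i\ne j}v(t_{ij})\gamma_{ij}\lambda_{ij}
=\sum_{i<j}v(t_{ij})\psi_{ij}\lambda_{ij}.
\]
This is \eqref{eqtype}.
\end{proof}

We recall some standard facts about decompositions of the diagonal,
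all valid in arbitrary characteristic \cite{cl,ctp}.  For a smooth
projective variety over an algebraically closed field, whether $n$
times the diagonal decomposes is unaffected by passage to a larger
algebraically closed field.  In a smooth projective family, the
property passes from the geometric generic fiber to every geometric
fiber.  It holds with $n=1$ for a retract rational variety, and in
particular for a stably rational one.  It holds with $n$ equal to the
degree of any generically finite dominant rational map from projective
space.

\begin{theorem}
\label{thexplicit}
Let $k'$ be an algebraically closed extension of $k$, and let
$a_{ij}\in k'$ be algebraically independent over $k$.  Then
\eqref{eqcubic} defines a smooth cubic threefold over $k'$, and no odd
multiple of its diagonal decomposes.
\end{theorem}

\begin{proof}
This cubic and $\calx_{\bar K}$ are obtained by base change from the
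same cubic over an algebraic closure of $k(a_{ij})$.  So it suffices to
treat $\calx_{\bar K}$, which is smooth by Proposition \ref{proptype}.
Suppose that $n$ times its diagonal decomposes.  By Proposition
\ref{propdiag}, $-n^2=\sum n_if_ig_i^\dagger$ on its Prym variety.
That variety has type $\typeR$, so each $f_ig_i^\dagger$ is an even
integer by Corollary \ref{corsummand}.  Therefore $n$ is even.
\end{proof}

In particular, there is a smooth cubic threefold which is not stably
rational over every algebraically closed field of transcendence degree
at least ten over its prime field.

\begin{proof}[Proof of Theorem \ref{tha}]
The cubic $X$ is a geometric generic fiber of the family of all smooth
cubic threefolds over the prime field.  The cubic of Theorem
\ref{thexplicit} is a geometric fiber of the same family.  So no odd
multiple of the diagonal of $X$ decomposes, and the remaining
assertions follow from the facts just recalled.
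\end{proof}

Schreieder \cite{schreieder} has shown that, over an uncountable
algebraically closed field, if one smooth hypersurface of a given
degree and dimension has no decomposition of the diagonal, then two
very general such hypersurfaces are not stably birational.  Theorem
\ref{tha} supplies the hypothesis.

\begin{corollary}
Over an uncountable algebraically closed field of any characteristic,
two very general cubic threefolds are not stably birational to each
other.
\end{corollary}

\begin{remark}
The argument needs many independent valuations, and gives no examples
over $\bar\ff_p$ or $\bar\rat$.  For curve classes over $\bar\ff_p$,
with $p$ odd, none are expected.  By a theorem of Schoen \cite{schoen},
the Tate conjecture for divisors on surfaces over finite fields
implies that some odd multiple of the minimal curve class is algebraic
on every principally polarized abelian variety over $\bar\ff_p$.
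\end{remark}

\begin{thebibliography}{99}

\bibitem{achter} J.~D. Achter, \emph{Arithmetic Torelli maps for cubic
surfaces and threefolds}, Trans. Amer. Math. Soc. \textbf{366} (2014);
arXiv:1005.2131.

\bibitem{ac} J.~D. Achter and S.~Casalaina-Martin, \emph{Putting the
$p$ back in Prym}, arXiv:2312.13263.

\bibitem{acv} J.~D. Achter, S.~Casalaina-Martin and C.~Vial,
\emph{Decomposition of the diagonal, intermediate Jacobians, and
universal codimension-2 cycles in positive characteristic},
arXiv:2007.07470.

\bibitem{acm} O.~Amini, D.~Corey and L.~Monin, \emph{Tropical
Abel--Jacobi theory}, preprint, 2025.

\bibitem{beauville} A.~Beauville, \emph{Vari\'et\'es de Prym et
jacobiennes interm\'ediaires}, Ann. Sci. \'Ecole Norm. Sup. (4)
\textbf{10} (1977).

\bibitem{bgf} T.~Beckmann and O.~de Gaay Fortman, \emph{Integral
Fourier transforms and the integral Hodge conjecture for one-cycles on
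abelian varieties}, Compos. Math. \textbf{159} (2023).

\bibitem{bbpz} C.~B\"ohning, H.-C. Graf von Bothmer, A.~Pirutka and
Z.~Zhang, \emph{Stable irrationality of quartic hypersurfaces},
arXiv:2611.15702.

\bibitem{cl} A.~Chatzistamatiou and M.~Levine, \emph{Torsion orders of
complete intersections}, Algebra Number Theory \textbf{11} (2017).

\bibitem{ciurca} T.~Ciurca, \emph{Prym varieties and cubic threefolds
over $\integ$}, arXiv:2409.15580.

\bibitem{cg} C.~H. Clemens and P.~A. Griffiths, \emph{The intermediate
Jacobian of the cubic threefold}, Ann. of Math. (2) \textbf{95} (1972).

\bibitem{coleman} R.~F. Coleman, \emph{The monodromy pairing}, Asian J.
Math. \textbf{4} (2000).

\bibitem{ctp} J.-L. Colliot-Th\'el\`ene and A.~Pirutka,
\emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e
stable}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{49} (2016).

\bibitem{cel} D.~Corey, J.~Ellenberg and W.~Li, \emph{The Ceresa class:
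tropical, topological and algebraic}, J. Inst. Math. Jussieu
\textbf{23} (2024).

\bibitem{egfs} P.~Engel, O.~de Gaay Fortman and S.~Schreieder,
\emph{Matroids and the integral Hodge conjecture for abelian
varieties}, arXiv:2507.15704.

\bibitem{es} P.~Engel and S.~Schreieder, \emph{On the degree of
subvarieties on abelian varieties}, arXiv:2606.31894.

\bibitem{fc} G.~Faltings and C.-L. Chai, \emph{Degeneration of abelian
varieties}, Ergeb. Math. Grenzgeb. (3), vol.~22, Springer, 1990.

\bibitem{green} M.~L. Green, \emph{Griffiths' infinitesimal invariant
and the Abel--Jacobi map}, J. Differential Geom. \textbf{29} (1989).

\bibitem{sga7} A.~Grothendieck, \emph{Mod\`eles de N\'eron et
monodromie}, SGA 7 I, Expos\'e IX, Lecture Notes in Math., vol.~288,
Springer, 1972.

\bibitem{gwena} T.~Gwena, \emph{Degenerations of cubic threefolds and
matroids}, Proc. Amer. Math. Soc. \textbf{133} (2005).

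\bibitem{harris} B.~Harris, \emph{Harmonic volumes}, Acta Math.
\textbf{150} (1983).

\bibitem{hotchkiss} J.~Hotchkiss, \emph{The rationality problem for
hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem{vk} E.~R. van Kampen, \emph{Komplexe in euklidischen
R\"aumen}, Abh. Math. Sem. Univ. Hamburg \textbf{9} (1933).

\bibitem{matsusaka} T.~Matsusaka, \emph{On a characterization of a
Jacobian variety}, Mem. Coll. Sci. Univ. Kyoto Ser. A Math.
\textbf{32} (1959).

\bibitem{murre} J.~P. Murre, \emph{Reduction of the proof of the
non-rationality of a non-singular cubic threefold to a result of
Mumford}, Compositio Math. \textbf{27} (1973).

\bibitem{nori} M.~V. Nori, \emph{Algebraic cycles and Hodge theoretic
connectivity}, Invent. Math. \textbf{111} (1993).

\bibitem{schoen} C.~Schoen, \emph{An integral analog of the Tate
conjecture for one-dimensional cycles on varieties over finite fields},
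Math. Ann. \textbf{311} (1998).

\bibitem{schreieder} S.~Schreieder, \emph{Variation of stable
birational types in positive characteristic}, \'Epijournal G\'eom.
Alg\'ebrique \textbf{3} (2019).

\bibitem{tz} Y.~Tschinkel and Z.~Zhang, \emph{Universal torsors over
quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

\bibitem{voisin} C.~Voisin, \emph{On the universal $\CH_0$ group of
cubic hypersurfaces}, J. Eur. Math. Soc. \textbf{19} (2017).

\bibitem{zharkov} I.~Zharkov, \emph{$C$ is not equivalent to $C^-$ in
its Jacobian: a tropical point of view}, Int. Math. Res. Not. (2015).

\end{thebibliography}

\end{document}
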